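\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{geometry}

\newcommand{\E}{\mathbb E}
\newcommand{\Pro}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Sd}{\mathbb S}
\newcommand{\1}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cU}{\mathcal U}
\newcommand{\diam}{\operatorname{diam}_2}

\newtheorem{twr}{Theorem}[section]
\newtheorem{lem}[twr]{Lemma}
\newtheorem{prop}[twr]{Proposition}
\newtheorem{cor}[twr]{Corollary}
\newtheorem{fak}[twr]{Fact}
\theoremstyle{definition}
\newtheorem{ex}[twr]{Example}
\newtheorem{rem}[twr]{Remark}

\begin{document}

\title{Two-sided estimates for suprema of canonical processes with heavy tails}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We find the order of $\E\max_{t\in T}\sum_i t_iX_i$ for every finite set $T$ and all independent symmetric random variables satisfying $\|X_i\|_{2p}\le\alpha\|X_i\|_p$ for $p\ge1$. The answer is a deterministic chaining functional, and the constants depend on $\alpha$ alone. In particular we obtain a majorizing measure theorem for Weibull variables with shape parameter $r<1$, for which both chaining with moments and the convex hull method are known to fail.

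\medskip\noindent
\textbf{\textit{AMS MSC 2020:}} 60E15, 60G17
\end{abstract}

\section{Introduction}

A canonical process is a family of random variables
$$X_t=\sum_{i=1}^m t_iX_i,\qquad t\in T\subset\R^m,$$
where $X_1,\ldots,X_m$ are independent and symmetric. Suprema of such processes include norms of random series in Banach spaces and operator norms of random matrices with independent entries. The basic problem is to describe
$$b_X(T)=\E\sup_{t\in T}X_t$$
through the geometry of $T$, up to constants independent of $T$ and $m$.

For light tails the problem is solved. The Gaussian case is the Fernique--Talagrand majorizing measure theorem \cite{Tal87}. Talagrand \cite{Tal94} treated the tails $\exp(-x^r)$ with $r\ge1$, and Lata{\l}a \cite{Lat97} treated log-concave tails under a growth condition. Random signs are the subject of the Bednorz--Lata{\l}a theorem \cite{BL}. Recently Hu, Wang and Wu \cite{HWW} settled the case of arbitrary log-concave tails (see also \cite{BMM}). Lata{\l}a and Tkocz \cite{LT} showed that $b_X(T)$ is comparable to the chaining functional $\gamma_X(T)$, built from the distances $\|X_s-X_t\|_{2^n}$, provided that the moments of $X_i$ grow at most linearly and not too slowly.

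Far less is known for heavier tails. In the i.i.d. case at most linear growth of moments is necessary for the equivalence of $b_X$ and $\gamma_X$, see \cite{LT}. This already excludes the Weibull tails $\exp(-x^r)$ with $r<1$. For them Bogucki \cite{Bog} found a two-sided bound, but it contains an expectation over a random permutation of the coordinates. Lata{\l}a \cite{Lat23} proposed the convex hull method as a substitute for chaining and asked whether it works for Weibull variables. Hu and Wang \cite{HW} proved that it does not. There are also general decomposition theorems \cite{BM,TalBook}, which reduce the problem to one about a positive process. The theorem of Park and Pham \cite{PP} describes positive selector processes by covers of events in the sample space, rather than by a chaining functional of $T$. To our knowledge no geometric description of $b_X(T)$ valid for all $T$ was known, even for a single $r<1$.

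We give such a description for all variables satisfying
\begin{equation}\label{mc}
\|X_i\|_{2p}\le\alpha\|X_i\|_p<\infty\quad\textrm{for all }p\ge1.
\end{equation}
This class contains all log-concave tails and all Weibull tails, as well as tails which alternate between log-concave and log-convex behaviour. In the i.i.d. case it is exactly the class in which weak and strong moments are comparable \cite{LS}.

From Meller's work \cite{Mel19} on quadratic forms under \eqref{mc} we quote the fact that $X_i$ behaves like a product of boundedly many independent variables with log-concave tails. We use it through one consequence: at the price of multiplying $X_i$ by a constant, its tail may be raised to any fixed power. Our functional involves caps resembling a device in that work, which goes back to Lata{\l}a and {\L}ochowski \cite{LL}: to split a deviation of probability $e^{-p}$ according to whether the $k$-th most important coordinate exceeds a cap of size polylogarithmic in $k/p$. In \cite{Mel19} the coordinates are ordered once and for all by the size of the coefficients. A general set $T$ carries no such order. We therefore attach separate caps to every point of a chain, and the main difficulty is to construct them. We do it by coupling a random point of $T$ with independent selectors, one selector at a time. The points of the chain themselves are supplied by the Bednorz--Lata{\l}a theorem, which we use and do not reprove.

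\section{Notation and main results}

Throughout, $T$ is a nonempty finite subset of $\R^m$, and $(\eps_i)$ denotes independent random signs. The nonincreasing rearrangement of $(|x_i|)$ is $(x_k^*)$. The letter $C$ stands for universal constants and $C(d)$ for constants depending only on $d$; their values may change from line to line. We write $a\sim^d b$ if $a\le C(d)b$ and $b\le C(d)a$.

As in \cite{Mel19}, for a positive integer $d$ let $\Sd(d)$ be the class of symmetric variables $X$ with $\|X\|_2=1/e$ and $\|X\|_{2p}\le2^d\|X\|_p$ for $p\ge1$. Rescaling the coordinates reduces \eqref{mc} to this case. Put
$$N_i(x)=-\ln\Pro(|X_i|\ge x),\qquad \theta_{i,l}=N_i(2^l)\quad(l=1,2,\ldots),\qquad \psi(x)=\min(x^2,1).$$
For $x\in\R$ and $h\in[0,\infty)$ define, with the convention $\max\emptyset=0$,
\begin{equation}\label{phi}
\varphi_i(x,h)=\psi(x)+\max\left\{\theta_{i,l}\ \big|\ l\ge1,\ \theta_{i,l}\le2^l|x|,\ \theta_{i,l}\le h\right\}.
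\end{equation}
One may think of $\theta_{i,l}$ as the cost of the deviation $|X_i|\ge2^l$ and of $2^l|x|$ as its gain. The maximum picks the most expensive deviation which pays for itself and whose cost does not exceed the \emph{cap} $h$. Note that $\varphi_i(x,h)$ is nondecreasing in $|x|$. For $x\in\R^m$, $h\in[0,\infty)^m$ and $p\ge1$ let
$$|x|_{h,p}=p\cdot\inf\Big\{\la>0\ \Big|\ \sum_i\varphi_i(x_i/\la,h_i)<p\Big\}.$$
This quantity is homogeneous in $x$, but it need not be a norm.

A sequence $(\cZ_n)_{n\ge0}$ of nonempty sets of pairs $(z,h)\in\R^m\times[0,\infty)^m$ is called \emph{admissible} if
$$|\cZ_0|=1,\qquad|\cZ_n|\le2^{2^n},\qquad\sum_ie^{-h_i}\le2^n\ \textrm{ for all }(z,h)\in\cZ_n.$$
Taking the infimum over all admissible sequences, we set
$$\Gamma_X(T)=\inf\ \max_{t\in T}\ \sum_{n\ge0}\ \min_{(z,h)\in\cZ_n}|t-z|_{h,2^n}.$$

\begin{twr}\label{main}
Let $X_1,\ldots,X_m$ be independent random variables from $\Sd(d)$. Then for every finite set $T\subset\R^m$,
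$$\E\max_{t\in T}\sum_it_iX_i\ \sim^d\ \Gamma_X(T).$$
\end{twr}

The proof is given in Section \ref{sproof}. First we show what the theorem says about Weibull variables. Recall that an increasing sequence $(\mathcal A_n)_{n\ge0}$ of partitions of $T$ is admissible if $\mathcal A_0=\{T\}$ and $|\mathcal A_n|\le2^{2^n}$. The cell of $\mathcal A_n$ containing $t$ is $A_n(t)$, and
$$\gamma_2(T)=\inf_{(\mathcal A_n)}\max_{t\in T}\sum_{n\ge0}2^{n/2}\diam(A_n(t)).$$
Let $D_i(A)=\max_{s,t\in A}|s_i-t_i|$ be the side lengths of the smallest coordinate box containing $A$. For $r\in(0,1]$ put
$$\Delta_{r,p}(A)=\max_{k\le m}D^*_k(A)\ln^{\frac1r-1}\Big(e+\frac kp\Big),\qquad
\gamma^{\mathrm{box}}_r(T)=\inf_{(\mathcal A_n)}\max_{t\in T}\sum_{n\ge0}2^n\Delta_{r,2^n}(A_n(t)).$$

\begin{cor}\label{weib}
Let $r\in(0,1]$ and let $X_i$ be independent and symmetric with $\Pro(|X_i|\ge x)=\exp(-x^r)$ for $x\ge0$. Then for every finite $T\subset\R^m$,
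$$\E\max_{t\in T}\sum_it_iX_i\ \sim^r\ \gamma_2(T)+\gamma^{\mathrm{box}}_r(T).$$
\end{cor}

\begin{proof}
Let $\beta=1/r-1$ and assume that $|T|\ge2$. After multiplication by a constant, $X_i$ belongs to $\Sd(d)$ with $d=d(r)$, and $\theta_{i,l}=\theta_l=a2^{lr}$ with $a=a(r)\ge2$. The condition $\theta_l\le2^l|x|$ now reads $|x|\theta_l^\beta\ge a^{1/r}$. Hence for a sufficiently large $L=L(r)\ge1$,
\begin{align}
|x|(1+h)^\beta\le1/L\quad&\Longrightarrow\quad\varphi_i(x,h)=\psi(x),\label{w1}\\
|x|(1+h)^\beta\ge L\quad&\Longrightarrow\quad\varphi_i(x,h)\ge\max\{1,(1+h)/L\}.\label{w2}
\end{align}
Indeed, in \eqref{w2} either $h<\theta_1$, and then $|x|\ge1$, or the largest $\theta_l\le h$ is at least $(1+h)/4$ and takes part in the maximum in \eqref{phi}.

To prove the upper bound, take nearly optimal sequences of partitions for $\gamma_2$ and $\gamma_r^{\mathrm{box}}$. Let $\mathcal A_0=\{T\}$, and for $n\ge1$ let $\mathcal A_n$ be the common refinement of their partitions of index $n-1$. To $A\in\mathcal A_n$ assign a point $z\in A$ and the caps $h_i=2\ln(e+k(i)2^{-n})$, where $k(i)$ is the position of $D_i(A)$ in the nonincreasing rearrangement. Then $\sum_ie^{-h_i}\le2^n$, and by \eqref{w1}
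$$|t-z|_{h,2^n}\le2^{n/2}\diam(A)+C(r)2^n\Delta_{r,2^n}(A)\quad\textrm{for }t\in A.$$
Since $\Delta_{r,p}$ is nonincreasing in $p$, we get $\Gamma_X(T)\le C(r)(\gamma_2(T)+\gamma^{\mathrm{box}}_r(T))$.

We turn to the lower bound. Theorem \ref{mm} and Lemma \ref{dom}(i) give $\gamma_2(T)\le C(r)b_X(T)$. Take $z^n,h^n,\la_n$ from Lemma \ref{scheme} with $G=2\Gamma_X(T)$, and put
$$J_n(t)=\{i\ |\ |t_i-z^n_i|(1+h^n_i)^\beta\ge L\la_n\}.$$
By \eqref{w2}, $J_0(t)=\emptyset$ and $\sum_{i\in J_n(t)}(1+h_i^n)\le L2^n$. So $|J_n(t)|\le L2^n$, and for a given $h^n$ the number of possible sets $J_n(t)$ is at most
$$e^{L2^n}\prod_i(1+e^{-h_i^n})\le e^{(L+1)2^n}.$$
Let $\mathcal B_n$ be the partition of $T$ according to the values, for all $k\le n$, of $z^k,h^k,\la_k,J_k$ and $(\lfloor t_i/\la_k\rfloor)_{i\in J_k}$. Then $\mathcal B_0=\{T\}$, and for $A\in\mathcal B_n$,
$$D_i(A)\le\la_n\ \textrm{ if }i\in J_n,\qquad D_i(A)\le2L\la_n(1+h_i^n)^{-\beta}\ \textrm{ if }i\notin J_n.$$
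In particular $D_i(A)\le2L\la_n\le8L\la_{n+1}$ for all $i$. Thus, once $\la_{n+1}$ is fixed, each $\lfloor t_i/\la_{n+1}\rfloor$ takes at most $8L+2$ values on $A$. By induction $|\mathcal B_n|\le\exp(C(r)2^n)$.

For $u\ge0$ at most $e^u2^n$ indices have $h^n_i<u$. So at most $(L+e^u)2^n$ indices have $D_i(A)>2L\la_n(1+u)^{-\beta}$, and therefore $\Delta_{r,2^n}(A)\le C(r)\la_n$. For a suitable $n_0=n_0(r)$ the partitions $\mathcal A_n=\mathcal B_{\max(n-n_0,0)}$ are admissible, and they give $\gamma_r^{\mathrm{box}}(T)\le C(r)\Gamma_X(T)$. Theorem \ref{main} completes the proof.
\end{proof}

\begin{rem}
For $r=1$ the number $\Delta_{r,p}(A)$ is the $\ell_\infty$-diameter of $A$, and Corollary \ref{weib} is Talagrand's theorem \cite{Tal94} for exponential variables. For $r<1$ a Weibull variable behaves like an exponential one times an independent factor with tail $\exp(-x^{1/\beta})$. The corollary says that on each cell this factor may be replaced by its quantiles, the smallest ones being assigned to the longest sides of the cell.
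\end{rem}

\begin{ex}
Let $T\subset[-1,1]^m$ and $|T|\le e^Q$, where $1\le Q\le m$. Keeping the trivial partition until the partition into singletons is allowed, we get for Weibull variables
$$b_X(T)\le C(r)\Big(\sqrt Q\,\diam(T)+Q\ln^{\frac1r-1}\big(e+\tfrac mQ\big)\Big).$$
This gives the correct order $\ln^{1/r}m$ for the standard basis and the correct order $m$ for the cube $\{-1,1\}^m$. For the cube $\gamma_X(T)$ is of order at least $m^{1/r}$, since some cell contains two points as long as $2^n<m$. The estimate also gives the bound $C(r)\sqrt{mQ}$ for the sets constructed in \cite{HW}, which the convex hull method cannot reach.
\end{ex}

Section \ref{sprel} draws the consequences of the product structure and collects some lemmas on chaining. In Section \ref{ssel} we construct the caps for positive selector processes. Section \ref{sproof} contains the proof of Theorem \ref{main}. The results quoted from the literature are stated in the Appendix.

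\section{Preliminary facts}\label{sprel}

In this section $X_1,\ldots,X_m$ are independent variables from $\Sd(d)$. The factorization of \cite{Mel16,Mel19} enters through the first lemma.

\begin{lem}\label{tails}
There is $\kappa=\kappa(d)\ge1$ such that
\begin{equation}\label{R}
N_i(\kappa u^dx)\ge uN_i(x)\ge2u\quad\textrm{for }u,x\ge1.
\end{equation}
In particular $\theta_{i,l}\ge\max\{2,(2^l/\kappa)^{1/d}\}$ and
\begin{equation}\label{S}
\sum_{l:\ \theta_{i,l}<\infty}8^l\theta_{i,l}^2e^{-\theta_{i,l}/8}\le C(d).
\end{equation}
\end{lem}

\begin{proof}
Chebyshev's inequality gives $N_i(1)\ge2$. Take $M,C_0,t_0$ from Theorem \ref{fact} and let $t=t_0x^{1/d}$. As $M$ is convex and $M(0)=0$,
$$N_i\big((C_0^2ut)^d\big)\ge M(C_0ut)\ge uM(C_0t)\ge uN_i(t^d)\ge uN_i(x).$$
This is \eqref{R} with $\kappa=(C_0^2t_0)^d$. The remaining claims follow by taking $x=1$.
\end{proof}

\begin{lem}\label{dom}
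\emph{(i)} We have $b_\eps(T)\le C(d)b_X(T)$. If $\zeta_i$ are independent and symmetric, and $\Pro(|\zeta_i|\ge Kx)\le\Pro(|X_i|\ge x)$ for all $x\ge1$, then $b_\zeta(T)\le C(d)Kb_X(T)$.

\emph{(ii)} Let $\Omega$ be a finite set of pairs $(i,l)$ and let $\zeta_i=\sum_{l:(i,l)\in\Omega}2^l\eps_{i,l}Y_{i,l}$. Here all the variables are independent, $\eps_{i,l}$ are signs, $Y_{i,l}\in\{0,1\}$ and $\E Y_{i,l}=e^{-\theta_{i,l}/4}$. Then $b_\zeta(T)\le C(d)b_X(T)$.
\end{lem}

\begin{proof}
(i) The function $v\mapsto\E\max_{t\in T}\sum_it_i\eps_iv_i$ is sublinear and even in each coordinate, so it is nondecreasing in each $|v_i|$. Since $\E|X_i|\ge2^{-d}/e$, Jensen's inequality gives the first claim. The variable $|\zeta_i|$ is stochastically dominated by $K(1+|X_i|)$, so $b_\zeta(T)\le K(b_\eps(T)+b_X(T))$.

(ii) Let $K=\kappa u^d$, where $u=u(d)$ is large. Fix $x\ge1$ and let $j$ be the least integer with $2^j\ge Kx$. If $|\zeta_i|\ge2Kx$, then $Y_{i,l}=1$ for some $l\ge j$. By \eqref{R},
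$$\Pro(|\zeta_i|\ge2Kx)\le\sum_{s\ge0}\exp\Big(-\frac u4\,2^{s/d}N_i(x)\Big)\le e^{-N_i(x)},$$
where the last step holds for large $u$ because $N_i(x)\ge2$. Now apply (i).
\end{proof}

Let $G>0$. We call a sequence $(\la_n)_{n\ge0}$ \emph{$G$-regular} if
$$\la_0=G,\qquad\la_{n-1}/\la_n\in\{1,4\}\ \textrm{ for }n\ge1,\qquad\sum_{n\ge0}2^n\la_n\le24G.$$
For such sequences $(\la_0,\ldots,\la_n)$ takes at most $2^n$ values.

\begin{lem}\label{reg}
If $\mu_n\ge0$ and $\sum_n2^n\mu_n\le G$, then there is a $G$-regular sequence with $\la_n\ge\mu_n$ for all $n$.
\end{lem}

\begin{proof}
Replace $\mu_0$ by $G$ and round every positive $\mu_n$ up to a number $G4^{-j}$ with an integer $j\ge0$. Now $\sum_n2^n\mu_n\le8G$. Put $\la_n=\max_k\mu_k\min(1,4^{k-n})$ and observe that $\sum_n2^n\min(1,4^{k-n})\le3\cdot2^k$.
\end{proof}

\begin{lem}\label{scheme}
If $G>\Gamma_X(T)$, then there is an admissible sequence $(\cZ_n)$ with the following property. To every $t\in T$ one can assign pairs $(z^n,h^n)\in\cZ_n$ and a $G$-regular sequence $(\la_n)$ so that $(z^n,h^n)=(t,0)$ for large $n$ and
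\begin{equation}\label{budget}
\sum_i\varphi_i\Big(\frac{t_i-z_i^n}{\la_n},h_i^n\Big)<2^n\quad\textrm{for all }n\ge0.
\end{equation}
\end{lem}

\begin{proof}
Choose $(\cZ_n)$ and $(z^n,h^n)$ with $\sum_n|t-z^n|_{h^n,2^n}<G$. Apply Lemma \ref{reg} to numbers $\mu_n$ slightly larger than $2^{-n}|t-z^n|_{h^n,2^n}$. For $2^n\ge m+|T|$ replace $\cZ_n$ by $T\times\{0\}$ and $(z^n,h^n)$ by $(t,0)$.
\end{proof}

Given a regular sequence $(\la_n)$ and vectors $t,z^0,z^1,\ldots$, we will always write
$$x^n=\frac{t-z^n}{\la_n},\qquad y^n=\frac{z^n-z^{n-1}}{5\la_n}.$$
Since $|y_i^n|\le\frac15|x^n_i|+\frac45|x_i^{n-1}|$, we have
\begin{equation}\label{incr}
\psi(y_i^n)\le\psi(x_i^n)+\psi(x_i^{n-1}).
\end{equation}

Each coordinate of a chain will be stopped just before its first large jump. This device is familiar from chaining with bracketing \cite{Oss} and from \cite[Chapter 9]{TalBook}. The next lemma controls the error it leaves.

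\begin{lem}\label{stop}
Let $(\la_n)$ be $G$-regular and let $a,a_0,a_1,\ldots$ be real numbers. Call an index $k$ \emph{bad} if $|a-a_k|\ge\la_k$, and put
$$P_n=\sum_{k\le n,\ k\textrm{ bad}}\la_k,\qquad\nu=\inf\{n\ge1\ |\ |a_n-a_{n-1}|>5\la_n\}.$$
Then
\begin{equation}\label{st}
|a-a_n|\le\la_n+9P_n+|a-a_0|\1_{\{0\textrm{ is bad}\}}\quad\textrm{for }n<\nu.
\end{equation}
Moreover, if $\nu<\infty$, then $\la_\nu\le P_\nu$.
\end{lem}

\begin{proof}
If $n$ is not bad, \eqref{st} is obvious. If all of $0,\ldots,n$ are bad, then $|a-a_n|\le|a-a_0|+5P_n$. In the remaining case let $k<n$ be the last index which is not bad. Then
$$|a-a_n|\le\la_k+5\sum_{k<j\le n}\la_j\le4\la_{k+1}+5P_n\le9P_n.$$
Finally, $5\la_\nu\ge\la_\nu+\la_{\nu-1}$, so one of the indices $\nu-1,\nu$ is bad.
\end{proof}

\begin{lem}\label{union}
Let $L\ge0$. For $n\ge0$ let $\mathcal S_n$ be a family of at most $e^{L2^n}$ random variables $S$, each satisfying $\E e^S\le e^{L2^n}$. Then there is a random variable $R\ge0$ with $\E R\le2L+2$ such that $S\le R2^n$ for all $n$ and $S\in\mathcal S_n$.
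\end{lem}

\begin{proof}
Take $R=2L+1+\sum_n\sum_{S\in\mathcal S_n}\exp(S-(2L+1)2^n)$ and use $\sum_ne^{-2^n}\le1$.
\end{proof}

\section{Estimates for positive selector processes}\label{ssel}

Let $\Omega$ be a finite set with weights $\theta_\om\in[2,\infty)$, and write $\theta(J)=\sum_{\om\in J}\theta_\om$. Let $Y_\om$ be independent $\{0,1\}$-valued variables with
$$\E Y_\om=\delta_\om:=e^{-\theta_\om/4}.$$
The caps will be read off from the sets $U_n(w)$ of the following proposition.

\begin{prop}\label{cont}
Let $W\subset[0,\infty)^\Omega$ be finite, let $G>0$ and suppose that $\E\max_{w\in W}\sum_\om w_\om Y_\om\le G$. Then there are families $\cU_n$, $n\ge0$, of subsets of $\Omega$ such that
$$|\cU_n|\le e^{C2^n},\qquad\sum_{\om\in U}e^{-\theta_\om}\le C2^n\ \textrm{ for }U\in\cU_n,$$
and for every $w\in W$ there are sets $U_n(w)\in\cU_n$ and numbers $\mu_n(w)>0$ with
$$\sum_{n\ge0}2^n\mu_n(w)\le6G,\qquad\theta\big(\{\om\notin U_n(w)\ |\ w_\om\ge\mu_n(w)\theta_\om\}\big)\le C2^n.$$
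\end{prop}

By homogeneity we assume in this section that $G=1$. For $k\ge0$ put
$$J_k(w)=\{\om\ |\ w_\om\ge2^{-k}\theta_\om\}.$$
First we give each level set its own selectors. This is an analogue of Talagrand's comparison for chopping maps of Bernoulli processes (see \cite{BL,TalBook}).

\begin{lem}\label{chop}
Let $Y_{k,\om}$, $0\le k\le K$, $\om\in\Omega$, be independent, with $Y_{k,\om}$ distributed as $Y_\om$. Then
$$\E\max_{w\in W}\sum_{k=0}^K2^{-k}\sum_{\om\in J_k(w)}\theta_\om Y_{k,\om}\le2.$$
\end{lem}

\begin{proof}
Fix $\om$ and let $f_k(w)=2^{-k}\theta_\om\1_{\{\om\in J_k(w)\}}$, so that $\sum_kf_k(w)\le2w_\om$. It suffices to show that for every $g\colon W\to\R$,
\begin{equation}\label{one}
\E\max_w\Big(g(w)+\sum_kf_k(w)Y_{k,\om}\Big)\le\E\max_w\big(g(w)+2w_\om Y_\om\big),
\end{equation}
and to apply this conditionally to each $\om$ in turn.

Let $\hat w$ be a (random) maximizer on the left. On an extended probability space choose a variable $Y$, distributed as $Y_\om$, which equals $1$ where $\hat w_\om$ is largest. That is,
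$$\Pro(Y=1,\ \hat w_\om\ge s)=\min\{\delta_\om,\Pro(\hat w_\om\ge s)\}\quad\textrm{for all }s.$$
Then $\E f_k(\hat w)Y_{k,\om}\le\E f_k(\hat w)Y$ for every $k$. So the left side of \eqref{one} is at most $\E(g(\hat w)+2\hat w_\om Y)$, which does not exceed the right side.
\end{proof}

For $J,U\subset\Omega$ and a probability measure $\rho$ on the subsets of $\Omega$ define
$$c(J,U)=\theta(J\setminus U)+\sum_{\om\in U}e^{-\theta_\om/2},\qquad F(J,\rho)=-\ln\sum_U\rho(U)e^{-c(J,U)}\ge0.$$
The next lemma is the heart of the proof. Fixing the law of the index and then using the minimax theorem goes back to Fernique, and is combined with mutual information in \cite{LZ,HW W}\footnote{Here \cite{HWW} is the work on log-concave tails quoted in the Introduction.}. Hiding a random set among selectors is also the idea of the proof of the spread lemma in \cite{MNSZ}. Here we hide its elements one by one, and only as long as this does not change the law of the selectors.

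\begin{lem}\label{meas}
There are probability measures $\rho_0,\rho_1,\ldots$ such that
$$\sum_{k\ge0}2^{-k}F(J_k(w),\rho_k)\le6\quad\textrm{for all }w\in W.$$
\end{lem}

\begin{proof}
The function $F(J,\cdot)$ is convex and continuous on a simplex. By compactness it is enough to consider sums over $k\le K$ for an arbitrary fixed $K$. By the minimax theorem it is then enough to find, for any random element $\mathbf w$ of $W$, measures $\rho_k$ with
\begin{equation}\label{avg}
\sum_{k\le K}2^{-k}\E F(J_k(\mathbf w),\rho_k)\le6.
\end{equation}

We construct variables $Y_{k,\om}$ and random sets $U_k$, going through all $\om$ for $k=0$, then for $k=1$, and so on. At the step $(k,\om)$ let $\mathcal F$ be the $\sigma$-field generated by the variables $Y$ constructed earlier, and let
$$q=\Pro(\om\in J_k(\mathbf w)\ |\ \mathcal F),\qquad\delta=\delta_\om.$$
The conditional law of $Y_{k,\om}\in\{0,1\}$ given $\mathcal F$ and $\mathbf w$ is defined as follows.
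\begin{enumerate}
\item[(a)] If $q>\delta$, we put $\om$ into $U_k$, and $Y_{k,\om}=1$ with probability $\delta$.
\item[(b)] If $q\le\delta$, we do not put $\om$ into $U_k$. If $\om\in J_k(\mathbf w)$, then $Y_{k,\om}=1$. Otherwise $Y_{k,\om}=1$ with probability $(\delta-q)/(1-q)$.
\end{enumerate}
In both cases $\Pro(Y_{k,\om}=1\,|\,\mathcal F)=\delta$, so the variables $Y_{k,\om}$ are independent. Lemma \ref{chop} yields
\begin{equation}\label{gain}
\sum_{k\le K}2^{-k}g_k\le2,\qquad\textrm{where }g_k=\E\sum_{\om\in J_k(\mathbf w)}\theta_\om Y_{k,\om}.
\end{equation}

Conditionally on $\mathcal F$, the step $(k,\om)$ contributes to $g_k$ the amount $\theta_\om q\delta\ge\delta^2$ in case (a) and $\theta_\om q$ in case (b). Its contribution to $\E c(J_k(\mathbf w),U_k)$ is $e^{-\theta_\om/2}=\delta^2$ in case (a) and $\theta_\om q$ in case (b). Hence
$$\E c(J_k(\mathbf w),U_k)\le g_k.$$
Conditionally on $\mathcal F$, the mutual information of $\mathbf w$ and $Y_{k,\om}$ is zero in case (a). In case (b) it equals
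$$q\ln\frac1\delta+(\delta-q)\ln\frac{\delta-q}{\delta(1-q)}+(1-\delta)\ln\frac1{1-q}\le\frac{\theta_\om q}4+0+q\le\theta_\om q,$$
where we used $1-\delta\le1-q$. The set $U_k$ is a function of $(Y_{j,\om})_{j\le k,\,\om\in\Omega}$, so Fact \ref{info} gives $I(\mathbf w;U_k)\le\sum_{j\le k}g_j$.

Let $\rho_k$ be the law of $U_k$. By the last part of Fact \ref{info},
$$\E F(J_k(\mathbf w),\rho_k)\le\E c(J_k(\mathbf w),U_k)+I(\mathbf w;U_k)\le g_k+\sum_{j\le k}g_j.$$
Together with \eqref{gain} this proves \eqref{avg}.
\end{proof}

It remains to replace the measures by small families of sets. This is where we pass from the weights $e^{-\theta_\om/2}$ to $e^{-\theta_\om}$.

\begin{lem}\label{round}
For every $\rho$ and $p\ge1$ there is a family $\cU$ of at most $e^{13p}$ subsets of $\Omega$, each with $\sum_{\om\in U}e^{-\theta_\om}\le3p$, such that whenever $F(J,\rho)\le p$, some $U\in\cU$ satisfies $\theta(J\setminus U)\le4p$.
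\end{lem}

\begin{proof}
Call $J$ \emph{good} if $F(J,\rho)\le p$; we may assume that good sets exist. For a good $J$ the family $\mathcal G(J)=\{U\ |\ c(J,U)\le2p\}$ satisfies
\begin{equation}\label{big}
\rho(\mathcal G(J))\ge e^{-p}-e^{-2p}\ge e^{-2p}.
\end{equation}
Let $\rho'$ be $\rho$ conditioned on $\{U\ |\ \sum_{\om\in U}e^{-\theta_\om/2}\le2p\}$. Then \eqref{big} holds for $\rho'$ too. Put
$$\Omega_0=\big\{\om\ \big|\ \rho'(\{U\ |\ \om\in U\})\ge e^{-4p}\big\},\qquad\Omega_1=\{\om\in\Omega_0\ |\ \theta_\om\le10p\},\qquad\Omega_2=\Omega_0\setminus\Omega_1.$$
We have $\sum_{\om\in\Omega_0}e^{-\theta_\om/2}\le2pe^{4p}\le e^{5p}$. Hence $|\Omega_1|\le e^{10p}$ and $\sum_{\om\in\Omega_2}e^{-\theta_\om}\le1$.

Every good $J$ satisfies $\theta(J\setminus\Omega_0)\le2p$. Otherwise, since $\theta_\om\ge2$, there would be $J'\subset J\setminus\Omega_0$ with $|J'|\le p+1$ and $\theta(J')>2p$. Each set in $\mathcal G(J)$ would meet $J'$, so $\rho'(\mathcal G(J))\le(p+1)e^{-4p}<e^{-2p}$, a contradiction.

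Good sets have at most $2^{|\Omega_1|}$ different traces on $\Omega_1$. Choose one good set for each trace, and draw $\lceil e^{12p}\rceil$ independent sets from $\rho'$. For a chosen $J$, the probability that none of them lies in $\mathcal G(J)$ is at most $\exp(-e^{10p})$. By the union bound there is a sample which meets $\mathcal G(J)$ for all the chosen $J$. So for every good $J$ it contains a set $U$ with $\theta((J\cap\Omega_1)\setminus U)\le2p$. The sets $U\cup\Omega_2$, with $U$ in this sample, form the required family.
\end{proof}

\begin{proof}[Proof of Proposition \ref{cont}]
Take $\rho_k$ from Lemma \ref{meas}. Let $\cU_n$ be the union, over $k\le2n$, of the families given by Lemma \ref{round} for $\rho_k$ and $p=6\cdot2^n$.

Fix $w\in W$ and write $F_k=F(J_k(w),\rho_k)$. As $F_0\le6$, there is a largest $k=k_n\le2n$ with $F_k\le6\cdot2^n$. Put $\mu_n(w)=2^{-k_n}$ and choose $U_n(w)\in\cU_n$ with $\theta(J_{k_n}(w)\setminus U_n(w))\le24\cdot2^n$. If $k_n<2n$, then $2^n<F_{k_n+1}/6$. Therefore
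$$\sum_n2^n\mu_n(w)\le\sum_n2^{-n}+\sum_{k\ge0}2^{-k}\sum_{n:\ 2^n<F_{k+1}/6}2^n\le2+\frac13\sum_{k\ge0}2^{-k}F_{k+1}\le6.$$
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sproof}

Both sides vanish if $T$ is a singleton, so we assume that $b:=b_X(T)>0$. The dependence on $t$ is often omitted from the notation.

\subsection*{The lower bound}

\emph{Step 1: the points of the chain.} By Lemma \ref{dom}(i), $b_\eps(T)\le C(d)b$. Theorem \ref{bern} gives decompositions $t=t'+t''$ and sets $B_n\subset\R^m$ with $|B_n|\le2^{2^n}$ such that
$$\|t'\|_1+\sum_{n\ge1}2^{n/2}\operatorname{dist}_2(t'',B_n)\le C(d)b\quad\textrm{for }t\in T.$$
Fix $z^0\in T$. By Khintchine's inequality $\|t-z^0\|_2\le C(d)b$. For $n\ge1$ let $z^n=z^n(t)$ be a point of $B_n$ closest to $t''$, and let
$$s_n=2^{-n/2}\Big(\|t''-z^n\|_2+\Big(\sum_{j>2^n}(t'^*_j)^2\Big)^{1/2}\Big).$$
Treating the $2^n$ largest coordinates of $t'$ separately, we see that $\sum_i\psi((t_i-z_i^n)/\la)\le2^{n+1}$ for all positive $\la\ge s_n$. Moreover $\sum_n2^ns_n\le C(d)b$, because
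$$\sum_n2^{n/2}\Big(\sum_{j>2^n}(t'^*_j)^2\Big)^{1/2}\le\sum_n2^{n/2}\sum_{k\ge n}2^{k/2}t'^*_{2^k}\le C\sum_k2^kt'^*_{2^k}\le C\|t'\|_1.$$
For $2^n\ge|T|$ redefine $z^n(t)=t$. Take $G=C(d)b$ large enough. Lemma \ref{reg} gives $G$-regular sequences $(\la_n(t))$ such that
\begin{equation}\label{chain}
\|t-z^0\|_2<G,\qquad\sum_i\psi(x_i^n)\le2^{n+1},\qquad\sum_i\psi(y_i^n)\le2^{n+2},
\end{equation}
the last bound by \eqref{incr}. As $t$ runs over $T$, the sequence $(z^k,\la_k)_{k\le n}$ takes at most $e^{C2^n}$ values.

\medskip\noindent
\emph{Step 2: a positive process.} Let $\Omega=\{(i,l)\ |\ \theta_{i,l}\le\ln(2m)\}$, which is finite by Lemma \ref{tails}. Take $Y_\om,\eps_\om,\zeta_i$ as in Lemma \ref{dom}(ii). For $\om=(i,l)\in\Omega$ apply Lemma \ref{stop} with $a=2^lt_i/\theta_\om$ and $a_n=2^lz_i^n/\theta_\om$. The stopping index is
$$\nu_\om=\inf\{n\ge1\ |\ 2^l|y_i^n|>\theta_\om\}.$$
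Put $v_\om(t)=2^l(t_i-z_i^{\nu_\om-1})$ if $\nu_\om<\infty$, and $v_\om(t)=0$ otherwise. We claim that
\begin{equation}\label{pos}
\E\max_{t\in T}\sum_\om|v_\om(t)|Y_\om\le C(d)b.
\end{equation}

Since $z^n=t$ for large $n$,
$$\sum_\om v_\om\eps_\om Y_\om=\sum_i(t_i-z_i^0)\zeta_i+40\sum_{n\ge1}\la_nS_n(t),\qquad S_n(t)=-\frac18\sum_{\om=(i,l)}2^ly_i^n\1_{\{n<\nu_\om\}}\eps_\om Y_\om.$$
The coefficient of $\eps_\om Y_\om$ in $S_n(t)$ is at most $\frac18\min(\theta_\om,2^l|y_i^n|)$ in absolute value. Using $\cosh u\le1+u^2e^{|u|}$, \eqref{S} and \eqref{chain}, we get
$$\ln\E e^{S_n(t)}\le\sum_{\om=(i,l)}e^{-\theta_\om/4}\,4^l\theta_\om^2\psi(y_i^n)\,e^{\theta_\om/8}\le C(d)2^n.$$
The variable $S_n(t)$ depends on $t$ only through $(z^k,\la_k)_{k\le n}$. Thus Lemmas \ref{union} and \ref{dom}(ii) imply
\begin{equation}\label{signed}
\E\max_{t\in T}\sum_\om v_\om(t)\eps_\om Y_\om\le C(d)b.
\end{equation}

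Next we bound the means. If $\nu=\nu_\om<\infty$, then $\la_{\nu-1}\le4\la_\nu\le4P_\nu$ by Lemma \ref{stop}. Also $|t_i-z_i^0|<\la_0$, so \eqref{st} gives $|v_\om|\le(13\theta_\om+2^l)P_\nu$. A bad index $k$ satisfies $2^l|x_i^k|\ge\theta_\om\ge1$, and hence $1\le4^l\psi(x_i^k)$. By \eqref{S} and \eqref{chain},
\begin{equation}\label{mean}
\sum_\om|v_\om|\E Y_\om\le\sum_{k\ge0}\la_k\sum_{\om=(i,l)}\psi(x_i^k)4^l(13\theta_\om+2^l)e^{-\theta_\om/4}\le C(d)\sum_{k\ge0}2^k\la_k\le C(d)b.
\end{equation}
Now \eqref{pos} follows from \eqref{signed}, \eqref{mean} and the Gin\'e--Zinn inequality (Fact \ref{gz}).

\medskip\noindent
\emph{Step 3: the caps.} By \eqref{pos} we may apply Proposition \ref{cont} to the vectors $(|v_\om(t)|)_\om$, $t\in T$. We obtain sets $U_n(t)$ and numbers $\mu_n(t)$ with $\sum_n2^n\mu_n(t)\le C(d)b$. Let $V_n(t)=\{\om\ |\ \nu_\om\le n\}$. If $\nu_{(i,l)}=k$, then $1\le4^l\psi(y_i^k)$, so
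$$\sum_{\om\in V_n}e^{-\theta_\om}\le\sum_{1\le k\le n}\ \sum_{\om=(i,l)}\psi(y_i^k)4^le^{-\theta_\om}\le C(d)2^n.$$
Define
$$h_i^n(t)=\min\big(\{\ln(2m)\}\cup\{\theta_{i,l}-1\ |\ (i,l)\in U_n\cup V_n\}\big),\qquad\Lambda_n(t)=\mu_n+5\sum_{k\ge n}\la_k.$$
The pair $(z^n(t),h^n(t))$ takes at most $e^{C2^n}$ values, and
\begin{equation}\label{caps}
\sum_ie^{-h_i^n}\le C(d)2^n,\qquad\sum_n2^n\Lambda_n\le C(d)b.
\end{equation}

Suppose that $\om=(i,l)$ satisfies $\theta_\om\le h_i^n$ and $\theta_\om\le2^l|t_i-z_i^n|/\Lambda_n$. The first condition forces $\om\in\Omega\setminus(U_n\cup V_n)$. In particular $\nu_\om>n$, so
$$\Lambda_n\theta_\om\le2^l|t_i-z_i^n|\le|v_\om|+5\theta_\om\sum_{k>n}\la_k,$$
and $|v_\om|\ge\mu_n\theta_\om$. By Proposition \ref{cont} the weights $\theta_\om$ of all such $\om$ add up to at most $C2^n$. Since $\Lambda_n\ge\la_n$, this and \eqref{chain} give
\begin{equation}\label{cost}
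\sum_i\varphi_i\Big(\frac{t_i-z_i^n}{\Lambda_n},h_i^n\Big)\le C2^n.
\end{equation}
Choose $n_0=n_0(d)\ge1$ large and put $\cZ_{n+n_0}=\{(z^n(t),h^n(t))\ |\ t\in T\}$ for $n\ge0$. By \eqref{caps} and \eqref{cost} these sets meet the conditions of admissibility, and
\begin{equation}\label{high}
\sum_{n\ge n_0}\min_{(z,h)\in\cZ_n}|t-z|_{h,2^n}\le\sum_{n\ge0}2^{n+n_0}\Lambda_n\le C(d)b.
\end{equation}

\medskip\noindent
\emph{Step 4: the first levels.} Let $D_i=\max_{t\in T}|t_i-z_i^0|$. By symmetry, Jensen's inequality (applied conditionally on $(|X_i|)_i$) and the fact that $z^0\in T$,
$$\E\max_iD_i|X_i|\le\E\max_{t\in T}|X_t-X_{z^0}|\le2b.$$
Put $q_i=\Pro(D_i|X_i|\ge8b)$. Markov's inequality and independence give $\prod_i(1-q_i)\ge3/4$, so $\sum_iq_i\le1/2$. Define $h$ by $e^{-h_i}=q_i+1/(2m)$. Then $\sum_ie^{-h_i}\le1$.

If $\theta_{i,l}\le h_i$, then $\Pro(|X_i|\ge2^l)>q_i$, and therefore $2^lD_i<8b$. So for $\la=\max(8b,G)$ the maximum in the definition of $\varphi_i((t_i-z_i^0)/\la,h_i)$ is taken over the empty set, and $\sum_i\varphi_i((t_i-z_i^0)/\la,h_i)<1$ by \eqref{chain}. We put $\cZ_n=\{(z^0,h)\}$ for $n<n_0$. These levels contribute at most $2^{n_0}\la\le C(d)b$. Together with \eqref{high} this proves that $\Gamma_X(T)\le C(d)b$.

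\subsection*{The upper bound}

Fix $G>\Gamma_X(T)$ and take $z^n,h^n,\la_n$ from Lemma \ref{scheme}. The pair $(z^0,h^0)$ does not depend on $t$, and $\|t-z^0\|_\infty<G$ by \eqref{budget}. Put
$$Q_i=\sum_{n\ge0}\la_n\varphi_i(x_i^n,h_i^n),\qquad\textrm{so that}\quad\sum_iQ_i\le24G.$$
Let $K=4^d\kappa$. Let $L_i$ be the largest $l\ge1$ with $|X_i|\ge K2^l$, and $L_i=0$ if there is none. Set $\xi_i=X_i/(2K)$ and $\Theta_i=\theta_{i,L_i}$, where $\theta_{i,0}:=1$. Then $|\xi_i|\le2^{L_i}$. By \eqref{R}, $\Pro(L_i=l)\le e^{-4\theta_{i,l}}$ for $l\ge1$. Hence $\Theta_i<\infty$ almost surely, and by \eqref{S}
\begin{equation}\label{expm}
\E4^{L_i}e^{2\Theta_i}\le C(d).
\end{equation}

Apply Lemma \ref{stop} with $a=2^{L_i}t_i/\Theta_i$ and $a_n=2^{L_i}z_i^n/\Theta_i$, and call the resulting index $\nu_i$. We stop the $i$-th coordinate when it makes a large jump or exceeds its cap, that is, at
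$$\tau_i=\min(\nu_i,\sigma_i),\qquad\sigma_i=\min\{n\ge0\ |\ \Theta_i>h_i^n\}.$$
Here $\sigma_i<\infty$, because $h^n=0$ for large $n$.

If $k<\sigma_i$ is bad, then $\Theta_i\le2^{L_i}|x_i^k|$ and $\Theta_i\le h_i^k$, so $\varphi_i(x_i^k,h_i^k)\ge\Theta_i$. (For $L_i=0$ this holds since $\psi(x_i^k)=1$.) It follows that $\Theta_iP_n\le Q_i$ for $n<\sigma_i$. It also follows, by \eqref{budget} with $n=0$, that $0$ is not bad if $\sigma_i>0$. Thus for $\tau_i\ge1$ inequality \eqref{st} gives
$$2^{L_i}|t_i-z_i^{\tau_i-1}|\le4\Theta_i\la_{\tau_i}+9Q_i.$$
If $\tau_i<\sigma_i$, then $\tau_i=\nu_i$ and $\Theta_i\la_{\tau_i}\le\Theta_iP_{\nu_i}\le Q_i$. If $\tau_i=\sigma_i$, then $\Theta_i>h_i^{\tau_i}$. Finally, if $\tau_i=0$, then $\Theta_i>h_i^0$ and $|\xi_i(t_i-z_i^0)|\le2^{L_i}G$. Summing over $i$ we obtain
\begin{equation}\label{dec}
\sum_i\xi_i(t_i-z_i^0)\le\sum_{n\ge1}\la_n\big(5S'_n(t)+4S''_n(t)\big)+13\sum_iQ_i+G\sum_i2^{L_i}\1_{\{\Theta_i>h_i^0\}},
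\end{equation}
where
$$S'_n(t)=\sum_i\xi_iy_i^n\1_{\{n<\tau_i\}},\qquad S''_n(t)=\sum_i\Theta_i\1_{\{\Theta_i>h_i^n\}}.$$

For a fixed $t$ the index $\tau_i$ is a function of $|X_i|$. So the summands of $S'_n(t)$ are independent and symmetric, and the $i$-th one is at most $\min(\Theta_i,2^{L_i}|y_i^n|)$ in absolute value. By \eqref{expm}, \eqref{incr} and \eqref{budget},
\begin{align*}
\ln\E e^{S'_n(t)}&\le\sum_i\psi(y_i^n)\,\E4^{L_i}\Theta_i^2e^{\Theta_i}\le C(d)2^n,\\
\ln\E e^{S''_n(t)}&\le\sum_ie^{-h_i^n}\,\E e^{2\Theta_i}\le C(d)2^n.
\end{align*}
Both variables depend on $t$ only through $(z^k,h^k,\la_k)_{k\le n}$, which takes at most $e^{C2^n}$ values. By Lemma \ref{union} the first term on the right side of \eqref{dec} is at most $CRG$ for all $t\in T$ simultaneously, where $\E R\le C(d)$. The second term is at most $CG$. The third does not depend on $t$, and its mean is at most $G\sum_ie^{-h_i^0}\E2^{L_i}e^{\Theta_i}\le C(d)G$. Since $\E X_{z^0}=0$, we conclude that $b_X(T)\le C(d)G$. Letting $G$ decrease to $\Gamma_X(T)$ finishes the proof. \qed

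\appendix
\section{Appendix}

Here we state the known results on which the proofs rely.

\begin{twr}[Meller, {\cite[Lemma 3.3]{Mel16}, \cite[Lemma 3.1]{Mel19}}]\label{fact}
There are constants $C_0,t_0\ge1$, depending only on $d$, with the following property. For $X\in\Sd(d)$ one can find, on an extended probability space, i.i.d. symmetric variables $X^1,\ldots,X^d$ such that $1+|X|\sim^d1+|X^1\cdots X^d|$, the function $M(t)=-\ln\Pro(|X^1|\ge t)$ is convex on $[0,\infty)$, and
$$M(t/C_0)\le-\ln\Pro(|X|\ge t^d)\le M(C_0t)\quad\textrm{for }t\ge t_0.$$
\end{twr}

\begin{twr}[Talagrand \cite{Tal87,TalBook}]\label{mm}
If $g_i$ are independent standard Gaussian variables, then $\gamma_2(T)\le Cb_g(T)$.
\end{twr}

\begin{twr}[Bednorz and Lata{\l}a {\cite[Theorem 1.1]{BL}}, combined with Theorem \ref{mm}]\label{bern}
For every finite $T\subset\R^m$ there are $T_1,T_2\subset\R^m$ such that $T\subset T_1+T_2$ and
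$$\sup_{t\in T_1}\|t\|_1+\gamma_2(T_2)\le Cb_\eps(T).$$
\end{twr}

\begin{fak}[cf. Gin\'e and Zinn \cite{GZ}]\label{gz}
Let $Y_\om\in\{0,1\}$ and signs $\eps_\om$ be independent, and let $V\subset\R^\Omega$ be finite. Then
$$\E\max_{v\in V}\sum_\om|v_\om|Y_\om\le\max_{v\in V}\sum_\om|v_\om|\E Y_\om+2\E\max_{v\in V}\sum_\om v_\om\eps_\om Y_\om.$$
\end{fak}

\begin{proof}
By symmetrization, $\E\max_v\sum_\om|v_\om|(Y_\om-\E Y_\om)\le2\E\max_v\sum_\om|v_\om Y_\om|\eps_\om$. Talagrand's contraction principle (see \cite[Theorem 4.12]{LedTal} and its proof) states that applying $1$-Lipschitz functions to the coordinates of a set does not increase $b_\eps$. Used conditionally on $(Y_\om)$, it removes the absolute values.
\end{proof}

\begin{fak}\label{info}
For random variables with finitely many values, let $I(A;B)$ be the relative entropy of the law of $(A,B)$ with respect to the product of its marginals. If $B$ is a function of $(Y_1,\ldots,Y_s)$, then
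$$I(A;B)\le\sum_{j\le s}I(A;Y_j\,|\,Y_1,\ldots,Y_{j-1}).$$
Moreover, if $\rho$ is the law of $B$, then for every real function $c$,
$$-\E\ln\sum_u\rho(u)e^{-c(A,u)}\le\E c(A,B)+I(A;B).$$
\end{fak}

\begin{proof}
The first claim is the data processing inequality together with the chain rule, see \cite[Chapter 2]{CT}. For the second, let $\rho_a$ be the law of $B$ given $A=a$. By Jensen's inequality,
$$\ln\sum_u\rho(u)e^{-c(a,u)}\ge\sum_{u:\ \rho_a(u)>0}\rho_a(u)\Big(-c(a,u)-\ln\frac{\rho_a(u)}{\rho(u)}\Big).$$
It remains to average over $a$.
\end{proof}

\end{document}
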